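\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\HH{\mathbb H}
\def\PP{\mathcal P}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\def\Mod{\operatorname{Mod}}
\def\dimP{\operatorname{dim_P}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{theorema}{Theorem A}

\title[Packing measure of Julia sets]{Packing measure of Julia sets and
escaping sets: the optimal gauge, and quasiregular maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine the gauge functions $h(t)=t^{2+o(1)}$ for which the escaping set
of every transcendental entire function has positive packing measure. If
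$h(t)/t^2$ is non-increasing, the condition is $\int_0 t\,dt/h(t)<\infty$.
Under this condition the fast escaping set has non-$\sigma$-finite measure, and
so does its intersection with the Julia set if no Fatou component is multiply
connected. If the condition fails, then some function in the Eremenko-Lyubich
class has a Julia set of measure zero. We also show that the fast escaping set
of every quasiregular self-map of $\R^d$ of transcendental type has packing
dimension~$d$. No growth hypothesis is needed.
\end{abstract}
\maketitle

\section{Introduction and results}
For a transcendental entire function $f$, let $F(f)$ be the Fatou set, that is,
the largest open set in which the iterates $f^n$ are normal. Let
$J(f):=\C\setminus F(f)$ be the Julia set and $I(f):=\{z: f^n(z)\to\infty\}$ the
escaping set. The latter contains the fast escaping set \cite{BH,RS12}
\begin{equation}\label{Af}
A(f):=\bigcup_{l\geq 0}\{z: |f^{n+l}(z)|\geq M^n(R,f)\ \text{for all}\ n\geq 0\}.
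\end{equation}
Here $M^n(\cdot,f)$ is the $n$-th iterate of $M(r,f):=\max_{|z|=r}|f(z)|$, and
$R$ is any sufficiently large number.

The Hausdorff dimension of these sets may be small, even in the
Eremenko-Lyubich class $B$ of functions with a bounded set of singular values;
see \cite{ReS,St}. The packing dimension $\dimP$ behaves differently. Rippon
and Stallard \cite{RS05} proved that $\dimP J(f)=2$ for all $f\in B$, and
Bergweiler \cite[Theorem~1.1]{Ber} generalized this as follows.

\begin{theorema}
If $f$ is a transcendental entire function without multiply connected Fatou
components and $\log\log M(r,f)/\log\log r\to\infty$ as $r\to\infty$, then
$\dimP(I(f)\cap J(f))=2$.
\end{theorema}

The hypothesis on the Fatou components cannot be omitted, by examples of Bishop
\cite{Bi} and Burkart \cite{Bu} with $\dimP J(f)<2$. Bergweiler and Rempe
\cite[Section~9]{BR} ask whether $\dimP I(f)=2$ for every transcendental
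entire~$f$. The area of $I(f)$ may be zero, and this happens for functions of
every positive order \cite{BC}. It is therefore natural to measure these sets
on a scale finer than dimension. For Hausdorff measures and functions of finite
order in $B$ this was done by Peter \cite{Pe}. Here we consider packing measures
and arbitrary functions.

A \emph{gauge function} is a non-decreasing function $h:(0,1]\to(0,\infty)$
with $h(t)\to0$ as $t\to0$. An \emph{$\eps$-packing} of $X\subset\R^d$ is a
finite family of disjoint closed balls with centers in $X$ and radii
$r_i\leq\eps$. Its \emph{$h$-sum} is $\sum_i h(r_i)$. Let $\PP_0^h(X)$ be the
limit, as $\eps\to0$, of the supremum of these sums. The packing measure is
\[
\PP^h(X):=\inf\Big\{\sum_{j=1}^\infty\PP_0^h(X_j):
X\subset\bigcup_{j=1}^\infty X_j\Big\}.
\]
Only the values of $h$ near $0$ matter. The gauge functions which refine the
notion of dimension $2$ are those with
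\begin{equation}\label{h2}
\lim_{t\to0}\frac{\log h(t)}{\log t}=2 .
\end{equation}
The decisive condition turns out to be
\begin{equation}\label{crit}
\int_0^\infty\frac{dx}{\psi(x)}<\infty,
\quad\text{where}\quad
\psi(x):=\sup_{e^{-x}\leq t\leq1}\frac{h(t)}{t^2}.
\end{equation}
If $h(t)/t^2$ is non-increasing, this says that $\int_0^1t\,dt/h(t)<\infty$.

\begin{theorem}\label{thm1}
Let $h$ be a gauge function satisfying \eqref{h2} and \eqref{crit}, and let $f$
be a transcendental entire function. Then $A(f)$ has non-$\sigma$-finite
$\PP^h$-measure. If $F(f)$ has no multiply connected component, then so does
$A(f)\cap J(f)$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $h$ be a gauge function satisfying \eqref{h2} but not \eqref{crit}. Then
there exists $f\in B$ with $\PP^h(J(f))=\PP^h(I(f))=0$.
\end{theorem}

Functions in $B$ satisfy the hypotheses of Theorem~A; see
\cite[Section~1]{Ber}. Thus \eqref{crit} is optimal even for the functions
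covered by that theorem. The following special case answers the question of
Bergweiler and Rempe.

\begin{cor}
Let $h(t)=t^2(\log(1/t))^\alpha$ for small $t$. Then $\PP^h(I(f))>0$ for all
transcendental entire $f$ if and only if $\alpha>1$. The same holds for
$I(f)\cap J(f)$ and for $J(f)$ in the class of functions without multiply
connected Fatou components. In particular, we always have $\dimP I(f)=2$, and
the growth condition in Theorem~A is superfluous.
\end{cor}

Our lower bounds do not rely on distortion estimates for the iterates. They
therefore extend to quasiregular maps $f:\R^d\to\R^d$, $d\geq2$, although the
dilatation of $f^n$ may tend to $\infty$. We refer to \cite{Ri} for these maps.
Such a map is of \emph{transcendental type} if it has an essential singularity
at $\infty$. Then $A(f)$ is again given by \eqref{Af}; see \cite{BDF}. The
Julia set $J(f)$ consists of the points $x$ such that
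$\R^d\setminus\bigcup_n f^n(U)$ has capacity zero for every neighborhood $U$
of~$x$. It is closed, non-empty and completely invariant, and it is the usual
Julia set if $f$ is entire \cite[Section~1]{BN}. A domain is called
\emph{hollow} if its complement has a bounded component.

\begin{theorem}\label{thm3}
Let $f:\R^d\to\R^d$ be quasiregular of transcendental type. Then
$\dimP A(f)=d$. If no component of $\R^d\setminus J(f)$ is hollow, then
$\dimP(A(f)\cap J(f))=d$.
\end{theorem}

In contrast, the Hausdorff dimension of $A(f)$ takes all values in $[1,3]$ when
$d=3$, as shown by Bergweiler and Tsantaris \cite{BT}. We do not determine the
optimal gauge functions for quasiregular maps.

It was suggested in \cite[Remark~3.1]{Ber} that Theorem~A might extend to
certain meromorphic functions. A \emph{direct tract} of a transcendental
meromorphic function $f$ is a component $D$ of $\{z:t_0<|f(z)|\leq\infty\}$,
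for some $t_0>0$, which contains no pole. A \emph{Baker wandering domain} is a
Fatou component whose forward images eventually lie in bounded multiply
connected Fatou components that surround $0$ and tend to $\infty$. For the more
special logarithmic tracts it is known that $\dimP J(f)=2$; see
\cite[Theorem~1.4]{BRS}.

\begin{theorem}\label{thm4}
Let $h$ be as in Theorem~\ref{thm1} and let $f$ be a transcendental meromorphic
function with a direct tract. Then $I(f)$ has non-$\sigma$-finite
$\PP^h$-measure. If $f$ has no Baker wandering domain, then so does
$I(f)\cap J(f)$.
\end{theorem}

For the lower bounds we construct a closed set $E$ of escaping points such that
a truncation of $\log|f^n|$ varies little on balls away from $E$. An energy
estimate then shows that wherever this function grows by a definite factor, a
definite proportion of the points are very close to $E$. We add the
contributions of all levels. This summation is modelled on Domar's proof
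\cite{Do} of the $\log\log$-theorem for subharmonic functions. The examples for
Theorem~\ref{thm2} are given by Cauchy integrals, a classical device used in
dynamics by Stallard \cite{St} and, for general tracts, by Rempe-Gillen
\cite{Re}.

\section{Preliminary lemmas}
We write $B(x,r)$ for an open ball in $\R^d$, put $S(r):=\partial B(0,r)$ and
denote Lebesgue measure by $|\cdot|$. The letters $c$ and $C$ stand for positive
constants which may change from line to line. In this section they depend only
on $d$. We begin with a standard category argument.

\begin{lemma}\label{baire}
Let $E\subset\R^d$ be closed and non-empty. If $\PP_0^h(E\cap U)=\infty$ for
every open set $U$ meeting $E$, then $E$ has non-$\sigma$-finite
$\PP^h$-measure.
\end{lemma}
\begin{proof}
Otherwise $E$ is covered by countably many sets $X_j$ with
$\PP_0^h(X_j)<\infty$. Finitely many disjoint closed balls remain disjoint if
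their centers are moved slightly, so $\PP_0^h(\overline{X_j})=\PP_0^h(X_j)$. By
Baire's theorem some $\overline{X_j}$ contains a non-empty set $E\cap U$ with
$U$ open. This is a contradiction.
\end{proof}

Let $L\geq1$. We call a continuous function $u:\R^d\to[0,\infty)$
\emph{$L$-admissible} if $u=\log|g|$ on $W:=\{u>0\}$, where $g:W\to\R^d$ is
$L$-quasiregular and non-constant in each component of $W$. The map $g$ is
regarded as part of the data. For Theorems~\ref{thm1} and~\ref{thm4} we only
need the case where $d=2$, $L=1$ and $g$ is holomorphic. Since $g$ is open, $u$
satisfies the maximum principle: its maximum over a closed ball is attained on
the boundary. The next lemma is Caccioppoli's inequality.

\begin{lemma}\label{energy}
An $L$-admissible function $u$ belongs to $W^{1,d}_{\rm loc}(\R^d)$, and
\[
\|\nabla u\|_{L^d(B(x,\rho))}\leq CL^2\sup_{B(x,2\rho)}u .
\]
\end{lemma}
\begin{proof}
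By a theorem of Reshetnyak (see \cite[Chapter~14]{HKM}), the function $\log|g|$
is a weak solution in $W$ of an equation
$\operatorname{div}\mathcal A(y,\nabla u)=0$, where
$\mathcal A(y,\xi)\cdot\xi\geq|\xi|^d/L$ and
$|\mathcal A(y,\xi)|\leq L|\xi|^{d-1}$. Let $\chi\geq0$ be smooth, supported in
$B(x,2\rho)$ and equal to $1$ on $B(x,\rho)$, with $|\nabla\chi|\leq2/\rho$.
For $\eps>0$ put $v:=\max\{u-\eps,0\}$. Then $v\chi^d$ has compact support in
$W$. Using it as a test function we obtain
\[
\frac1L\int\chi^d|\nabla v|^d\leq dL\int v|\nabla\chi|\,(\chi|\nabla v|)^{d-1}.
\]
H\"older's inequality gives $\|\chi\nabla v\|_d\leq dL^2\|v\nabla\chi\|_d$. Now
let $\eps\to0$.
\end{proof}

We say that a non-empty closed set $E$ \emph{controls} $u$ if $g(W\setminus E)$
contains none of the spheres $S(t)$ with $t>1$. The following lemma is a variant
of Bohr's covering theorem.

\begin{lemma}\label{osc}
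There exists $C_0=C_0(d)$ such that if $u$ is $L$-admissible and controlled by
$E$, then
\[
|u(x)-u(y)|\leq C_0L\quad\text{whenever}\quad|x-y|\leq\tfrac12\dist(x,E).
\]
\end{lemma}
\begin{proof}
We use two facts about the conformal modulus of path families.
\begin{itemize}
\item[(i)] If two disjoint sets both meet $S(t)$ for all $t\in(e^a,e^b)$, then
the family of paths joining them in $\{e^a<|w|<e^b\}$ has modulus at least
$c(b-a)$; see \cite[Theorem~10.12]{Va}.
\item[(ii)] A non-constant $L$-quasiregular map $g$ satisfies Poletsky's
inequality $\Mod g(\Gamma)\leq L\Mod\Gamma$; see \cite[Theorem~II.8.1]{Ri}.
\end{itemize}
Assume that $u(x)\neq u(y)$, and let $a<b$ lie strictly between these values.
In particular, $a>0$. Put $\rho:=|x-y|$ and $\Omega:=W\cap B(x,2\rho)$. Since
$\Omega\cap E=\emptyset$, we can apply (i) to $g(W\cap\overline B(x,\rho))$ and
$\R^d\setminus g(\Omega)$. Let $\Gamma'$ be the resulting path family.

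Each path in $\Gamma'$ has a maximal lift under $g|_\Omega$ starting in
$\overline B(x,\rho)$. As the path ends outside $g(\Omega)$, the lift leaves
every compact subset of $\Omega$; see \cite[Section~II.3]{Ri}. Since $u>a$ on the
lift, it accumulates on $\partial B(x,2\rho)$ and so has length at least
$\rho$. The lifts lying in a component $\Omega_i$ of $\Omega$ therefore form a
family $\Gamma_i$ of modulus at most $|\Omega_i|/\rho^d$. By (ii),
\[
c(b-a)\leq\Mod\Gamma'\leq\sum_i\Mod g(\Gamma_i)\leq L|\Omega|/\rho^d\leq CL.
\qedhere
\]
\end{proof}

\section{A lower bound for packings}
We first consider a single level. Put $\kappa:=2d^2+4$.

\begin{lemma}\label{local}
For $\Lambda\geq1$ there exist $c_1,C_1>0$, depending only on $d$ and $\Lambda$,
with the following property. Let $u$ be $L$-admissible and controlled by $E$.
Let $\rho,N>0$, let $a,b\in\R^d$ with $|a-b|\leq\Lambda\rho$, and denote by
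$Z(t)$ the open $t$-neighborhood of the segment $[a,b]$. Suppose that
\[
u\leq N/4\ \text{in}\ B(a,\rho),\qquad u(b)=N,\qquad
u\leq4N\ \text{in}\ Z(4\rho).
\]
If $C_1L\rho/N\leq\delta\leq\rho/4$, then $Z(2\rho)$ contains at least
$c_1L^{-\kappa}(\rho/\delta)^d$ disjoint closed balls of radius $\delta$ with
centers in $E$.
\end{lemma}
\begin{proof}
By scaling we may assume that $\rho=1$. Covering $Z(1)$ by a bounded number of
unit balls with centers in $Z(1)$, we deduce from Lemma~\ref{energy} that
\begin{equation}\label{en}
\|\nabla u\|_{L^d(Z(1))}\leq CL^2N .
\end{equation}
Hence, for all $s$ in a subset of $(\frac12,1)$ of measure at least $\frac14$,
the restriction of $u$ to $\partial B(b,s)$ is a Sobolev function whose gradient
has $L^d$-norm at most $CL^2N$. Morrey's inequality on this
$(d-1)$-dimensional sphere yields
\[
|u(y)-u(y')|\leq CL^2N|y-y'|^{1/d}\quad\text{for}\ y,y'\in\partial B(b,s).
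\]
By the maximum principle the sphere contains a point where $u\geq N$. Thus it
contains a cap of radius $cL^{-2d}$ where $u\geq N/2$. Integrating over $s$ we
see that $G:=\{y\in B(b,1):u(y)\geq N/2\}$ satisfies
\begin{equation}\label{G}
|G|\geq cL^{-2d(d-1)}.
\end{equation}

Put $H:=\{x\in Z(1):\dist(x,E)<3\delta\}$. For $y\in G$ the segment from $y$ to
$y+a-b$ lies in $Z(1)$, and the values of $u$ at its endpoints differ by at
least $N/4$. Divide it into at most $2\Lambda/\delta$ pieces of length at most
$\delta$. If the initial point of a piece has distance at least $2\delta$ from
$E$, then $u$ changes by at most $C_0L$ over this piece, by Lemma~\ref{osc}.
With $C_1:=16\Lambda C_0$, these changes add up to at most $N/8$. All other
pieces lie in $H$. For almost every $y\in G$ the function $u$ is absolutely
continuous on the segment, and thus
\[
\frac N8\leq\Lambda\int_0^1(\mathbf 1_H|\nabla u|)(y+t(a-b))\,dt .
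\]
We integrate over $G$ and use H\"older's inequality and \eqref{en} to obtain
\[
\frac N8|G|\leq\Lambda\int_H|\nabla u|\leq CL^2N|H|^{(d-1)/d}.
\]
Together with \eqref{G} this gives $|H|\geq cL^{-\kappa}$.

Now take a maximal set of points in $E\cap Z(1+3\delta)$ with mutual distances
greater than $2\delta$. The closed balls of radius $\delta$ around them are
disjoint and lie in $Z(2)$. Those of radius $5\delta$ cover $H$, so the number
of points is at least $c|H|\delta^{-d}$.
\end{proof}

Next we add up the levels. Let $h$ be a gauge function and put
\[
\psi(x):=\sup_{e^{-x}\leq t\leq1}\frac{h(t)}{t^d}
\quad\text{and}\quad
\sigma_m:=\sum_{k=m}^\infty\psi(k)^{-1/(d-1)} .
\]
For $d=2$, condition \eqref{crit} says that $\sigma_1<\infty$.

\begin{proposition}\label{pack}
Suppose that $h(t)=o(t)$ as $t\to0$ and that $\sigma_1<\infty$. Let
$0<\eta<r\leq1$ and $\eps>0$. Then there exist $c_2>0$ and $m_0$ such that the
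following holds for integers $m\geq m_0$ and $1\leq L\leq(5/4)^m$. If $u$ is
$L$-admissible and controlled by $E$, and if $p\in\R^d$ satisfies
\[
u=0\ \text{in}\ B(p,\eta)\quad\text{and}\quad\sup_{B(p,r)}u>4^m,
\]
then $E\cap B(p,2r)$ has an $\eps$-packing with $h$-sum at least
$c_2L^{-\kappa}\sigma_m^{1-d}$.
\end{proposition}
\begin{proof}
Choose $\delta_k\in[e^{-k},1]$ with $h(\delta_k)\geq\frac12\psi(k)\delta_k^d$.
As $\psi(k)\to\infty$, we have $\delta_k\to0$. Hence
$\psi(k)\delta_k^{d-1}\leq2h(\delta_k)/\delta_k\to0$, that is,
\begin{equation}\label{dk}
\delta_k=o\big(\psi(k)^{-1/(d-1)}\big).
\end{equation}

Let $r_k$ be the largest $s\leq2r$ such that $u\leq4^k$ in $B(p,s)$, and put
$\theta_k:=r_{k+1}-r_k\geq0$. Then $r_k\geq\eta$ for all $k$, $r_m\leq r$, and
$r_k=2r$ for large $k$. We call $k\geq m$ \emph{good} if
\[
\theta_k\geq\tfrac14\theta_{k-1}\quad\text{and}\quad
\theta_k\geq\psi(k)^{-1/(d-1)}.
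\]
We have $\sum_{k\geq m}\theta_k\geq r$. The indices violating the first
condition contribute at most $r/2$ to this sum. Those violating the second one
contribute at most $\sigma_m$, which is less than $r/4$ if $m_0$ is large. So
the finitely many intervals $I_k:=(r_k-5\theta_k,r_k+\theta_k)$ with good $k$
cover a set of length at least $r/4$. By Vitali's covering lemma there is a set
$\mathcal K$ of good indices whose intervals are disjoint and have total length
at least $r/12$. Thus
\begin{equation}\label{sumt}
\sum_{k\in\mathcal K}\theta_k\geq\frac r{72}.
\end{equation}

Let $k\in\mathcal K$. Since $r_k<2r$, there is a point $b$ with $|b-p|=r_k$ and
$u(b)=4^k$. Put $\rho_k:=\eta\theta_k/(8r)$, so that
$\rho_k\leq\min\{\eta/4,\theta_k/8\}$. Let $a$ be the point of $[p,b]$ with
$|a-p|=r_{k-1}-\rho_k$. Then $|a-b|=\theta_{k-1}+\rho_k\leq\Lambda\rho_k$ with
$\Lambda:=32r/\eta+1$. Moreover,
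\[
B(a,\rho_k)\subset B(p,r_{k-1}),\qquad Z(4\rho_k)\subset B(p,r_{k+1}),
\]
and $|x-p|\in I_k$ for $x\in Z(2\rho_k)$. If $m_0$ is large, then
$\delta_k\leq\min\{\rho_k/4,\eps\}$ by \eqref{dk}, and
\[
C_1L\rho_k4^{-k}\leq C_1(5/16)^k\leq e^{-k}\leq\delta_k .
\]
Hence Lemma~\ref{local} applies with $N=4^k$, $\rho=\rho_k$ and
$\delta=\delta_k$. The balls obtained for different $k\in\mathcal K$ are
disjoint, because the $I_k$ are. Together they form an $\eps$-packing of
$E\cap B(p,2r)$ with $h$-sum at least
\[
c_1L^{-\kappa}\sum_{k\in\mathcal K}\Big(\frac{\rho_k}{\delta_k}\Big)^dh(\delta_k)
\geq\frac{c_1}{2}\Big(\frac{\eta}{8r}\Big)^dL^{-\kappa}
\sum_{k\in\mathcal K}\theta_k^d\,\psi(k).
\]
By H\"older's inequality,
\[
\Big(\sum_{k\in\mathcal K}\theta_k\Big)^d\leq
\sigma_m^{d-1}\sum_{k\in\mathcal K}\theta_k^d\,\psi(k),
\]
and the conclusion follows from \eqref{sumt}.
\end{proof}

\section{Proof of Theorems \ref{thm1}, \ref{thm3} and \ref{thm4}}
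We treat the three theorems together. In Theorems~\ref{thm1} and~\ref{thm3} we
put $t_0:=1$ and $D:=\{x:|f(x)|>1\}$. In Theorem~\ref{thm4} we let $D$ be the
direct tract. In each case $|f|=t_0$ on $\partial D$. Let $K$ be the dilatation
of $f$, so that $K=1$ and $d=2$ in Theorems~\ref{thm1} and~\ref{thm4}.

The additional hypothesis in the second part of each theorem implies that
\begin{equation}\label{J}
J(f)\cap S(t)\neq\emptyset\quad\text{for all large}\ t.
\end{equation}
For Theorems~\ref{thm1} and~\ref{thm3} this holds because $J(f)\neq\emptyset$.
For Theorem~\ref{thm4} we use \cite[Theorem~5.2]{BRS}: if $f$ has a direct tract,
then a Fatou component containing a Jordan curve that surrounds a sufficiently
large disk about $0$ is a Baker wandering domain.

For large $r$ put $M(r):=\sup\{|f(x)|:x\in D,\ |x|\leq r\}$. Then
\begin{equation}\label{growth}
\lim_{r\to\infty}\frac{M(\lambda r)}{M(r)}=\infty
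\quad\text{for every}\ \lambda>1 .
\end{equation}
In Theorems~\ref{thm1} and~\ref{thm3} we have $M(r)=M(r,f)$, and this is
\cite[Lemma~3.3]{Ber06}. For a direct tract, $\log M(r)$ is a convex function of
$\log r$ whose derivative tends to $\infty$ by a theorem of Fuchs
\cite[Theorem~2.1]{BRS}, and \eqref{growth} follows.

By \eqref{growth} we can fix $t_1>t_0$ such that $M(r)\geq2r$ and
$M(2r)\geq2M(r)$ for $r\geq t_1$. For such $r$ let $q_n\geq1$ be the integer
part of $\log_2(M^n(2r)/M^n(r))$. Given a positive integer $\nu$, we have
$M(2s)\geq2^\nu M(s)$ for large $s$. Applying this $q_n$ times we obtain
$q_{n+1}\geq\nu q_n$ for large $n$. Hence
\begin{equation}\label{super}
\lim_{n\to\infty}\frac1n\log\log\frac{M^n(2r)}{M^n(r)}=\infty
\quad\text{for}\ r\geq t_1 .
\end{equation}

Let $D_n$ be the open set of all $x$ with $f^k(x)\in D$ for $0\leq k<n$, where
$D_0=\R^d$. For $r\geq t_1$ we put
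\[
A_{r,n}:=\{x\in D_n:|f^n(x)|\geq M^n(r)\}\quad\text{and}\quad
A_r:=\bigcap_{n\geq0}A_{r,n}.
\]
Since $f$ is open, $|f(y)|<M(s)$ if $y\in D$ and $|y|<s$. Thus
$A_{r,n+1}\subset A_{r,n}$. In particular, if $x\in A_{r,n}$, then
$x,f(x),\dots,f^{n-1}(x)$ lie in the closed set $\{y\in D:|f(y)|\geq t_1\}$. It
follows that $A_{r,n}$ and $A_r$ are closed. Clearly
$f(A_r)\subset A_r\subset I(f)$, and $A_r\subset A(f)$ in the situation of
Theorems~\ref{thm1} and~\ref{thm3}.

For $s\geq M^n(t_1)$ we define
\[
u_{n,s}:=\log^+\frac{|f^n|}{s}\ \text{in}\ D_n,\qquad
u_{n,s}:=0\ \text{elsewhere}.
\]
This function vanishes outside the closed set $A_{t_1,n}\subset D_n$, and so it
is continuous. Hence it is $K^n$-admissible, with $g=f^n/s$.

The first part of the next lemma is essentially known; cf.\
\cite[Theorem~1.4]{BDF} and \cite[Section~3]{BRS}.

\begin{lemma}\label{spheres}
If $t$ is sufficiently large, then $S(t)$ meets $A_{t/2}$. If in addition
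\eqref{J} holds, then $S(t)$ meets $A_{t/4}\cap J(f)$.
\end{lemma}
\begin{proof}
We claim that for large $r$ the set $f(D\cap B(0,2r))$ contains a sphere $S(t')$
with $t'>2M(r)$. Otherwise $\R^d\setminus B(0,2r)$ controls $u_{1,2M(r)}$. This
function vanishes on $S(r)$, so by Lemma~\ref{osc} it is at most $C_0K$ on
$S(3r/2)$. Thus $M(3r/2)\leq2e^{C_0K}M(r)$, contradicting \eqref{growth} for
large $r$. So the claim holds for $r\geq t_2$, say, where $t_2\geq t_1$.

We show by induction on $n$ that if $r\geq t_2$ and $t\geq2r$, then
$u_{n,M^n(r)}$ is positive somewhere on $S(t)$. This is clear for $n=0$. If it
holds for $n$, we apply it with $M(r)$ and $t'$ in place of $r$ and $t$. The
resulting point of $S(t')$ has a preimage in $D\cap B(0,2r)$, and
$u_{n+1,M^{n+1}(r)}$ is positive there. The maximum principle completes the
induction step. Thus the nested compact sets $S(t)\cap A_{t/2,n}$ are non-empty,
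which proves the first assertion.

Now assume \eqref{J} and let $x\in S(t)\cap A_{t/2}$. If $x\in J(f)$, we are
done. Otherwise let $V$ be the component of $\R^d\setminus J(f)$ containing $x$.
If $t$ is large, then $J(f)$ controls $v_n:=u_{n,M^n(t/4)}$ for all $n$, by
\eqref{J} and the backward invariance of $J(f)$. Given $y\in V$, we join $x$ to
$y$ by a path in $V$ and apply Lemma~\ref{osc} finitely many times along it.
This gives $C_y$, independent of $n$, such that
\[
v_n(y)\geq v_n(x)-C_yK^n\geq\log\frac{M^n(t/2)}{M^n(t/4)}-C_yK^n .
\]
By \eqref{super} this is positive for large $n$, so $y\in A_{t/4}$. Hence
$\overline V\subset A_{t/4}$. The connected set $S(t)$ meets both $V$ and
$J(f)$, and so it meets $\partial V\subset A_{t/4}\cap J(f)$.
\end{proof}

In Theorems~\ref{thm1} and~\ref{thm4} let $h$ be the given gauge function. In
Theorem~\ref{thm3} let $h(t)=t^s$ with an arbitrary $s\in(1,d)$. Then $h$
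satisfies the hypotheses of Proposition~\ref{pack}. Moreover,
\begin{equation}\label{final}
K^{-\kappa n}\sigma_{m_n}^{1-d}\to\infty\quad\text{whenever}\quad
m_n/n\to\infty .
\end{equation}
Indeed, $K=1$ in the first case, and $\sigma_m^{1-d}$ is a constant multiple of
$e^{(d-s)m}$ in the second.

Fix $R\geq t_1$ such that Lemma~\ref{spheres} applies for $t\geq R$, and put
$R_n:=M^n(R)$. Let $Y:=J(f)$ if \eqref{J} holds and $Y:=\R^d$ otherwise. All
three theorems follow once we show that $A_R\cap Y$ has non-$\sigma$-finite
$\PP^h$-measure.

Since $\psi$ is unbounded, $\PP_0^h$ is infinite on non-empty open sets. So if
$Y=\R^d$ and $A_R$ contains a closed ball, we can apply Lemma~\ref{baire} to
this ball. If $Y=J(f)$, then $Y$ does not meet the interior of $A_R$, as the
iterates omit $B(0,R)$ there. We may therefore assume in both cases that
\begin{equation}\label{noint}
Y\ \text{contains no interior point of}\ A_R .
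\end{equation}

We define
\[
E_n:=\{x\in D_n:f^n(x)\in A_{2R_n}\cap Y\},\qquad
E:=\overline{\bigcup_{n\geq0}E_n},\qquad u_n:=u_{n,8R_n}.
\]
If $x\in E_j$ and $n\geq j$, then $x\in D_n$ and
\begin{equation}\label{Ej}
|f^n(x)|\geq M^{n-j}(2R_j)\geq M^{n-j}(R_j)=R_n .
\end{equation}
Hence $E\subset A_R\cap Y$. By Lemma~\ref{spheres}, every sphere $S(t)$ with
$t>8R_n$ meets $A_{2R_n}\cap Y$. Thus $E$ is non-empty and controls $u_n$ for
every $n$.

Let $U$ be an open set meeting $E$. Choose $j$, a point $x\in E_j$ and
$r\in(0,1]$ with $B(x,3r)\subset U$. By \eqref{noint} there exists
$p\in B(x,r)\setminus A_R$. Since the sets $A_{R,n}$ are closed and nested,
there exists $\eta\in(0,r)$ such that $B(p,\eta)\cap A_{R,n}=\emptyset$ for all
large $n$. For these $n$ we have $u_n=0$ in $B(p,\eta)$. On the other hand,
\eqref{super} and \eqref{Ej} yield integers $m_n$ with $m_n/n\to\infty$ such
that $u_n(x)>4^{m_n}$ for large $n$. In particular, $K^n\leq(5/4)^{m_n}$ for
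large $n$.

Given $\eps>0$, Proposition~\ref{pack} now shows that for all large $n$ the set
$E\cap U$ has an $\eps$-packing with $h$-sum at least
$c_2K^{-\kappa n}\sigma_{m_n}^{1-d}$. Thus $\PP_0^h(E\cap U)=\infty$ by
\eqref{final}, and Lemma~\ref{baire} completes the proof. \qed

\section{Proof of Theorem \ref{thm2}}
Let $\psi$ be as in \eqref{crit}. We shall construct $f\in B$ such that
$\psi(\log^+(1/\dist(z,J(f))))$ is locally integrable. The function has one
tract, whose angular width is at most of order $1/\psi(x)$ where
$\log\log M(r,f)\approx x$. The divergence of the integral in \eqref{crit} is
what allows so thin a tract to reach $\infty$.

We may assume that $\psi$ is unbounded, since otherwise we can replace $h(t)$ by
$t^2\log(e/t)$. By \eqref{h2} we have $\log\psi(x)=o(x)$. Put $\gamma:=1/40$ and
\[
\Psi_0(x):=\sup_{y\geq0}\psi(x+y)e^{-\gamma y}\quad\text{for}\ x\geq0 .
\]
Then $\Psi_0\geq\psi$. For large $x$ the terms with $y\geq x$ are at most
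$\psi(2y)e^{-\gamma y}\leq1$, and so $\Psi_0(x)\leq\psi(2x)$. Let
$\Psi(x):=\Psi_0(x)/\Psi_0(0)$ for $x\geq0$ and $\Psi(x):=1$ for $x<0$. Then
$\Psi$ is unbounded, $\int_0^\infty dx/\Psi(x)=\infty$ and
\begin{equation}\label{Psi}
1\leq\Psi(x)\leq\Psi(x+y)\leq e^{\gamma y}\Psi(x)
\quad\text{for}\ x\in\R,\ y\geq0 .
\end{equation}

In the rest of this section $C$ and the constants implied by $\asymp$ are
absolute. In particular, they do not depend on the small parameter $\eps>0$
below. We write $\HH_t:=\{w:\re w>t\}$, and $dA$ is area measure.

In the strip $\Sigma:=\{\zeta:|\im\zeta|<2\pi\}$ we define
\[
\vartheta(\zeta):=\int_{-\infty}^\infty\frac{dt}{\Psi(4t)\cosh((\zeta-t)/8)}
\quad\text{and}\quad
\Theta(\zeta):=a+3+\eps\int_0^\zeta\vartheta(\xi)\,d\xi .
\]
Here $a\geq5$ is an absolute integer constant to be chosen shortly. For real
$x,y$ with $|y|<\pi/4$ we have $|\arg\cosh(x+iy)|<\pi/4$ and
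$|\cosh(x+iy)|\asymp e^{|x|}$. Since $4\gamma<1/8$, it follows from \eqref{Psi}
that
\begin{equation}\label{Theta}
\re\Theta'(\zeta)\asymp|\Theta'(\zeta)|\asymp\frac{\eps}{\Psi(4\re\zeta)} .
\end{equation}
Thus $\Theta$ is univalent in $\Sigma$. It is real and increasing on $\R$, with
$\Theta(x)\to\infty$ as $x\to\infty$. We take $\eps$ so small that
$|\Theta'|\leq1/(2\pi)$. Then $|\Theta(\zeta)-\Theta(\re\zeta)|\leq1$. Hence
$\Phi:=\exp\circ\,\Theta$ is univalent in $\Sigma$, the quotient $\Phi'/\Phi$ is
bounded, and $\Phi(\zeta)\to\infty$ as $\re\zeta\to\infty$. For
$\tau\in\{-1,0,1\}$ let
\[
\Sigma_\tau:=\{\zeta:\re\zeta>-\tau,\ |\im\zeta|<\pi+\tau\}.
\]

\begin{lemma}\label{cauchy}
There exist an entire function $f$ and an absolute constant $K_0$, independent
of $a$, such that $|f(\Phi(\zeta))-\exp(e^\zeta)|\leq K_0$ for
$\zeta\in\Sigma_0$ and $|f|\leq K_0$ outside $\Phi(\Sigma_0)$.
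\end{lemma}
\begin{proof}
For $\tau=\pm1$ and $z\notin\Phi(\partial\Sigma_\tau)$ put
\[
g_\tau(z):=\frac1{2\pi i}\int_{\partial\Sigma_\tau}
\frac{\exp(e^\zeta)\Phi'(\zeta)}{\Phi(\zeta)-z}\,d\zeta .
\]
On the horizontal sides we have $|\exp(e^\zeta)|=\exp(-e^{\re\zeta}\cos1)$, so
the integral converges locally uniformly. Let
$f_\tau:=\exp(\exp\Phi^{-1})-g_\tau$ in $\Phi(\Sigma_\tau)$ and $f_\tau:=-g_\tau$
outside $\Phi(\overline{\Sigma_\tau})$. The residue theorem, applied in
$\Sigma_1\setminus\overline{\Sigma_{-1}}$, shows that $f_1=f_{-1}$ where both are
defined. So these functions define an entire function $f$.

Take $\tau=1$ if $z\in\Phi(\Sigma_0)$ and $\tau=-1$ otherwise. In both cases
$z\notin\Phi(B(\zeta,1))$ for all $\zeta\in\partial\Sigma_\tau$. Koebe's one
quarter theorem gives $|\Phi(\zeta)-z|\geq|\Phi'(\zeta)|/4$, and thus
$|g_\tau(z)|\leq\frac2\pi\int_{\partial\Sigma_\tau}|\exp(e^\zeta)|\,|d\zeta|$.
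\end{proof}

We fix $a$ such that $e^{a-4}\geq10K_0$. For $\omega\in\HH_{a-4}$ we can then
write $f(\Phi(\log\omega))=e^{G(\omega)}$, where $G$ is holomorphic and
$|G(\omega)-\omega|\leq1/4$. By Cauchy's estimate, $|G'-1|\leq1/4$ in
$\HH_{a-3}$. So $G$ is univalent there, and $G(\HH_{a-3})\supset\HH_{a-2}$ by
Rouch\'e's theorem. We put
\[
\phi(w):=\Theta(\log G^{-1}(w))\quad\text{for}\ w\in\HH_{a-2}.
\]
Then $\exp\circ\,\phi$ is univalent and $f(e^{\phi(w)})=e^w$. With the
abbreviation $x=\log|w|$, used from now on, \eqref{Psi} and \eqref{Theta} yield
\begin{equation}\label{phi}
|\phi(w)-\Theta(x)|\leq1\quad\text{and}\quad
|\phi'(w)|\asymp\frac{\Theta'(x)}{|w|}\asymp\frac{\eps}{|w|\Psi(4x)} .
\end{equation}
In particular, $\re\phi\geq a+2$ and $|\im\phi|\leq1$.

If $|f(z)|>e^{a-2}$, then Lemma~\ref{cauchy} shows that $z=\Phi(\zeta)$ with
$\zeta\in\Sigma_0$ and $e^\zeta\in\HH_{a-3}$. Hence $z=e^{\phi(w)}$ with
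$w=G(e^\zeta)\in\HH_{a-2}$. It follows that $f$ is a universal covering over
$\{|z|>e^{a-2}\}$. Thus $f\in B$, and $I(f)\subset J(f)$ by
\cite[Theorem~1]{EL}. It also follows that $f$ maps $B(0,e^{a+2})$ into itself,
so this disk lies in $F(f)$.

Let $X:=\exp^{-1}(J(f))$ and $T:=\phi(\HH_a)$. By the above and the invariance of
$J(f)$, we have $X\subset T+2\pi i\Z$, and $\phi(w)\in X$ implies $w\in X$. Put
\[
\ell(w):=\log^+\frac1{\dist(w,X)}\in[0,\infty],\qquad
\lambda(w):=\log\frac4{|\phi'(w)|}
\]
and $\ell_n:=\min\{\ell,n\}$. For small $\eps$, \eqref{Psi} and \eqref{phi} give
\begin{equation}\label{lam}
1\leq\lambda(w)\leq2x+\log(C/\eps).
\end{equation}
Koebe's one quarter theorem, applied to $\phi$ in $B(w,e^{-\ell(w)})$, shows that
$\ell(\phi(w))\leq\lambda(w)+\ell(w)$ for $w\in\overline{\HH_a}$. As
$\lambda\geq1$, we obtain
\begin{equation}\label{rec}
\ell_n(\phi(w))\leq\lambda(w)+\ell_{n-1}(w)
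\quad\text{for}\ w\in\overline{\HH_a},\ n\geq1 .
\end{equation}
For integers $j\geq a$ let $Q_j:=\{z:j\leq\re z\leq j+1,\ |\im z|\leq\pi\}$.
Finally, put
\[
W(s,t):=\Psi(s)+e^{s/2}t^{-2}.
\]

\begin{lemma}\label{integral}
If $\eps$ is sufficiently small, then there exists $C_2$ such that
\[
\int_{Q_j}\Psi(s+\ell_n)\,dA\leq C_2W(s,j)
\quad\text{for all}\ n\geq0,\ s\geq0,\ j\geq a .
\]
\end{lemma}
\begin{proof}
Put $V_j:=\{w\in\overline{\HH_a}:|\re\phi(w)-j|\leq2\}$. For $w\in V_j$ we see
from \eqref{phi} that $x$ lies in the interval $I_j$ on which
$|\Theta-j|\leq3$. Since $x\geq\log a>1$ and $\Theta(x)\leq a+3+x$, we have
\begin{equation}\label{Ij}
j\leq Cx\ \text{for}\ w\in V_j,\qquad\text{and}\qquad
\int_{I_j}\Theta'(x)\,dx\leq6 .
\end{equation}

First we estimate the integral over $Q_j\setminus T$. The boundary of $T$ is the
unbounded curve $y\mapsto\phi(a+iy)$. For $w=a+iy$ with $|y|\geq a$ we have
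$|dy|/|w|\leq2|dx|$. Thus \eqref{phi} and \eqref{Ij} show that the part of
$\partial T$ in the strip $|\re z-j|\leq2$ has length at most $C$. Let
$0<t\leq1/2$. Each disk of radius $t/2$ centered on $\partial T$ contains an arc
of $\partial T$ of length at least $t/2$. So a $t$-separated set of points of
$\partial T$ within distance $t$ of $Q_j$ has at most $C/t$ elements. Hence
\[
|\{z\in Q_j:\dist(z,\partial T)<t\}|\leq Ct .
\]
For $z\in Q_j\setminus T$ we have
$\dist(z,X)\geq\min\{1,\dist(z,\partial T)\}$. Together with \eqref{Psi} this
yields an absolute constant $C_3\geq\pi$ such that
\begin{equation}\label{out}
\int_{Q_j\setminus T}\Psi(s+\ell_n)\,dA\leq
\Psi(s)\int_{Q_j\setminus T}e^{\gamma\ell}\,dA\leq C_3\Psi(s).
\end{equation}

Next we show that
\begin{equation}\label{contr}
\int_{V_j}W(s+\lambda(w),\re w)\,|\phi'(w)|^2\,dA\leq C\sqrt\eps\,W(s,j).
\end{equation}
If $s\leq\lambda$, then $\Psi(s+\lambda)\leq\Psi(2\lambda)$. If $s>\lambda$, then
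$\Psi(s+\lambda)\leq e^{2\gamma s}\leq e^{s/2-\lambda/4}$. So the integrand is at
most
\begin{equation}\label{two}
\Psi(2\lambda)|\phi'|^2+
Ce^{s/2}\left(|\phi'|^{9/4}+\frac{|\phi'|^{3/2}}{(\re w)^2}\right).
\end{equation}
By \eqref{Psi} and \eqref{lam} we have
$\Psi(2\lambda)\leq C\eps^{-2\gamma}\Psi(4x)$. In view of \eqref{phi}, the first
term in \eqref{two} is thus at most $C\sqrt\eps\,\Theta'(x)/|w|^2$. Since
$dA=|w|^2\,dx\,d(\arg w)$, its integral over $V_j$ is at most
$C\sqrt\eps\leq C\sqrt\eps\,\Psi(s)$ by \eqref{Ij}. Using
$|\phi'|\leq C\eps/|w|$ and $j\leq C\log|w|$, we can bound the second term by
\[
C\eps\,\frac{e^{s/2}}{j^2}\,(\log|w|)^2
\left(\frac1{|w|^{9/4}}+\frac1{|w|^{3/2}(\re w)^2}\right).
\]
The function of $w$ occurring here is integrable over $\HH_a$. This proves
\eqref{contr}.

We now prove the lemma by induction on $n$, with $C_2:=2C_3$. The case $n=0$ is
clear. Suppose that the conclusion holds for $n-1$. The rectangles
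$Q=Q_k+2\pi i\nu$ with $k\geq a$ and $\nu\in\Z$ tile $\overline{\HH_a}$. By
\eqref{Psi} and \eqref{phi}, the oscillation of $\lambda$ on each of them is at
most $C$. Using \eqref{rec}, the periodicity of $\ell$ and the induction
hypothesis, we find for every $w\in Q$ that
\begin{align*}
\int_{\phi(Q)}\Psi(s+\ell_n)\,dA
&\leq C|\phi'(w)|^2\int_{Q_k}\Psi\big(s+\lambda(w)+\ell_{n-1}(z)\big)\,dA(z)\\
&\leq CC_2|\phi'(w)|^2\,W(s+\lambda(w),\re w).
\end{align*}
For small $\eps$ the diameter of $\phi(Q)$ is at most $1$, so $Q\subset V_j$ if
$\phi(Q)$ meets $Q_j$. We average over $w\in Q$, sum over these $Q$ and apply
\eqref{contr}. This gives
\[
\int_{Q_j\cap T}\Psi(s+\ell_n)\,dA\leq CC_2\sqrt\eps\,W(s,j)
\leq\tfrac12C_2W(s,j),
\]
provided $\eps$ is less than an absolute constant. Adding \eqref{out} completes
the induction.
\end{proof}

We fix $\eps$ accordingly, take $s=0$ and let $n\to\infty$. It follows that
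$\Psi\circ\ell$ is integrable over each $Q_j$, where $\Psi(\infty):=\infty$. Put
$\ell^*(z):=\log^+(1/\dist(z,J(f)))$. Then $\ell^*(z)=0$ for $|z|\leq e^a$, and
$\ell^*(e^w)\leq\ell(w)$ for $w\in\HH_a$ by Koebe's one quarter theorem. Hence
$\Psi\circ\ell^*$ is locally integrable in $\C$. In particular, $J(f)$ has area
zero.

Let $Z$ be a compact subset of $J(f)$ and let $Z_\eta$ be its closed
$\eta$-neighborhood, where $0<\eta\leq1$. If the disks $B_i$ with radii $r_i$
form an $\eta$-packing of $Z$, then $\ell^*\geq\log(1/r_i)$ in $B_i$. Thus
\[
\sum_ih(r_i)\leq\sum_ir_i^2\,\psi\Big(\log\frac1{r_i}\Big)
\leq\frac{\Psi_0(0)}\pi\int_{Z_\eta}\Psi(\ell^*(z))\,dA(z).
\]
As $|Z|=0$, the right hand side tends to $0$ with $\eta$. So $\PP_0^h(Z)=0$, and
hence $\PP^h(J(f))=0$. Since $I(f)\subset J(f)$, this proves
Theorem~\ref{thm2}. \qed

\end{document}
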